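\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Em}{{\mathbb E}}
\newcommand{\Pm}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}
\title{Random traveling waves in gasless combustion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the burning of a one-dimensional solid with ignition kinetics and a random
reaction rate. The model is a system with no comparison principle, and its fronts are
observed to be chaotic even in a uniform medium. For rough media with independent cells
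and arbitrarily weak disorder, we prove that the front almost surely has an asymptotic
speed and follows the statistics of one of finitely many random traveling waves. If
sufficiently reactive cells occur with positive probability, then the wave is unique,
the speed is deterministic, and a central limit theorem holds. We also prove linear
spreading, bounded width and existence of transition fronts in arbitrary heterogeneous
media, for the optimal range of ignition temperatures.
\end{abstract}

\section{Introduction}

This paper concerns the gasless combustion system
\begin{equation}\label{sys}
T_t=T_{xx}+g(x,\omega)f(T)Y,\qquad Y_t=-g(x,\omega)f(T)Y,\qquad x\in\Rm .
\end{equation}
Here $T$ is the temperature and $Y$ is the fraction of unburnt fuel. The function $f$ is
bounded and Lipschitz on $\Rm$ and is $C^1$ on $[\theta,\infty)$. For some $\kappa>0$,
\begin{equation}\label{f}
f(T)=0\ \hbox{ for }T\le\theta,\qquad f(T)\ge\kappa\min(T-\theta,1)\ \hbox{ for }T\ge\theta,
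\qquad 0<\theta<\tfrac12 .
\end{equation}
This includes the cut-off Arrhenius rate $(1-e^{-K(T-\theta)_+})e^{-E/T}$ for all $K,E>0$.
The initial data are front-like: $T_0$ is nonincreasing, $Y_0$ is nondecreasing, and for
some $A\ge0$,
\begin{equation}\label{data}
(T_0,Y_0)=(1,0)\ \hbox{ for }x<-A,\qquad (T_0,Y_0)=(0,1)\ \hbox{ for }x>0 .
\end{equation}
We call the case $A=0$ the step. The position of the front is measured by the burnt mass
\[
X(t)=\int_\Rm\big({\bf 1}_{x>0}-Y(t,x)\big)\,dx .
\]

The random medium consists of independent unit cells:
\[
g(k+x,\omega)=\omega_k(x)=\sum_{j\ge0}\zeta_{k,j}\,e_j(x),\qquad k\in{\mathbb Z},\quad 0\le x<1 .
\]
We make two assumptions about it.
\begin{itemize}
\item[(H1)] The functions $e_j\in C[0,1]$ span a dense subspace of $L^2(0,1)$. The variables
$\zeta_{k,j}$ are independent, and $\zeta_{k,j}$ has a compactly supported Lipschitz density
$p_j$. The series converges uniformly in $x$ and in the choice of coefficients from the
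supports of the $p_j$. Its sum always lies in an interval $[g_{\min},g_{\max}]\subset(0,\infty)$.
\item[(H2)] Almost surely $\omega_0$ is \emph{rough}, meaning that it is not Lipschitz on any interval.
\end{itemize}
For an example, let $e_0=1$ and let the other $e_j$ be the dyadic tent functions of height one.
Give each tent of width $2^{-l}$ a coefficient equal to $\eps2^{-l/2}$ times an independent copy
of a fixed bounded variable. This is L\'evy's construction of the Brownian bridge with
bounded coefficients. Both $\eps$ and the spread of $\zeta_{k,0}$ may be as small as we wish.

Nolen and Ryzhik \cite{NR} proved three theorems for the scalar equation
$u_t=u_{xx}+g(x,\omega)f_0(u)$ with an ignition nonlinearity: solutions spread at a
deterministic speed, random traveling waves exist, and transition fronts exist in every
heterogeneous medium (for the last, see also \cite{MRS}). Uniqueness and stability
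\cite{MNRR,Z}, a central limit theorem \cite{N}, and homogenization in several dimensions
\cite{LZ,ZZ} followed. All of this work rests on the comparison principle. The scalar equation
describes a flame only if fuel and heat diffuse at the same rate. In a powder compact, a
standard example of a frozen random combustible medium \cite{MR}, the fuel does not diffuse
and the model is (\ref{sys}). We ask what becomes of the three theorems for this system.

The loss of the comparison principle changes the dynamics. For constant $g$, traveling
waves exist \cite{LL} and are stable under a spectral condition \cite{GLSS}. At high activation
energy, however, asymptotic and numerical studies find pulsations, period doubling and
chaos \cite{MS,BM}. Rigorous work in this regime treats singular limits \cite{MW} and
free-interface approximations \cite{FR}; see \cite{MKBSG} for slowly varying periodic media.
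When the fuel does diffuse, the temperature is known to stay bounded \cite{LRR}, and the front
has been located for linear kinetics, where its speed is determined by the leading edge
\cite{CQ}. As far as we know, no asymptotic speed has been established for the Cauchy problem
for (\ref{sys}) away from a stable wave, even when $g$ is constant.

\subsection*{Asymptotic speeds}

Our main result is that disorder, however weak, forces the speed to exist.

\begin{thm}\label{thm:speed}
Assume (\ref{f}), (H1) and (H2).

(i) There are finitely many constants $c_1,\dots,c_J>0$, depending only on $f$ and the law of
$g$, with the following property. For any initial data (\ref{data}), the limit
$c=\lim_{t\to\infty}X(t)/t$ exists almost surely and equals one of the $c_i$. Moreover,
$(T,Y)(t,c't)$ tends to $(1,0)$ if $c'<c$ and to $(0,1)$ if $c'>c$.

(ii) Let $e_0=1$. Fix $f$, the $e_j$ and $p_j$ for $j\ge1$, and a bounded open interval $U$.
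There is $\Lambda$, depending only on these, such that the following holds whenever $p_0>0$ on
$U$ and $\Pm(\zeta_{0,0}>\Lambda)>0$. The speed is a deterministic constant $c^*$, we have
$\sup_{t\ge0}|\Em X(t)-c^*t|<\infty$, and
\[
\frac{X(t)-c^*t}{\sqrt t}\ \Longrightarrow\ {\mathcal N}(0,D).
\]
The constants $c^*>0$ and $D\ge0$ do not depend on the initial data.
\end{thm}

There is no stability assumption and no bound on the activation energy. In (ii) the highly
reactive cells may be arbitrarily rare. Without them we do not know whether several speeds
can occur, although this is what one would expect if the uniform medium had two stable
regimes of burning. We also do not prove that $D>0$. Unlike \cite{NR}, we use independence and
roughness in an essential way.

\subsection*{Random traveling waves}

The waves of \cite{Shen,NR} are functions of the medium. A chaotic front need not be determined
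by its medium, so we define a wave through its law. For a solution with $X(t_n)=n$, set
\[
\Theta_n(g,T,Y)=\big(g(n+\cdot),\ T(t_n+\cdot,n+\cdot),\ Y(t_n+\cdot,n+\cdot)\big).
\]
We give such triples the topology of $L^1_{loc}$.

\begin{definition}\label{def:wave}
A {\bf random traveling wave} is a $\Theta_1$-invariant law of a triple $(g,T,Y)$ such that
\begin{itemize}
\item[(i)] $g$ has the prescribed distribution;
\item[(ii)] $(T,Y)$ is a transition front (Definition \ref{def:front}) with $X(0)=0$;
\item[(iii)] for some integer $r$, the pair $\big(g|_{x<r},(T,Y)|_{t\le0}\big)$ is independent of $g|_{x>r}$.
\end{itemize}
\end{definition}

\begin{thm}\label{thm:wave}
Assume (\ref{f}), (H1) and (H2). The ergodic random traveling waves form a nonempty finite
set $\{P_1,\dots,P_J\}$, and $P_i$ has speed $c_i$. For any initial data (\ref{data}) and almost
every medium there is an index $i$ such that $X(t)/t\to c_i$ and
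\[
\frac1n\sum_{k=1}^n\delta_{\Theta_k(g,T,Y)}\to P_i\quad\hbox{weakly.}
\]
In the setting of Theorem \ref{thm:speed}(ii), $J=1$.
\end{thm}
Here the solution is extended to $t<0$ by its initial data.

\subsection*{Transition fronts}

Both theorems rely on estimates that hold in every medium. With $z=x-X(t)$, these are
\begin{equation}\label{bounds}
\begin{gathered}
C^{-1}\le X'(t)\le C,\qquad T\le C\min(1,e^{-z/C}),\qquad |T-1|\le\varpi(-z),\\
Y\le Ce^{z/C},\qquad Y=1\ \hbox{ for }z\ge C,
\end{gathered}
\end{equation}
where $\varpi$ is a bounded function that tends to $0$ at $+\infty$. The next definition adapts
the notion of \cite{Shen,BH} to the system.

\begin{definition}\label{def:front}
A solution of (\ref{sys}) on $\Rm\times\Rm$ with $T\ge0$ and $0\le Y\le1$ is a {\bf transition
front} if, for all sufficiently negative $t$, it satisfies (\ref{bounds}) with some fixed $C$ and
$\varpi$ and has the following shape:
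\begin{itemize}
\item[(S)] $T(t,\cdot)-\theta$ has a single zero $\xi(t)$, is positive to the left of it, and is
nonincreasing to the right of it.
\end{itemize}
\end{definition}

\begin{thm}\label{thm:front}
Assume (\ref{f}), and let $g$ be any measurable function with $0<g_{\min}\le g\le g_{\max}$.

(i) The solution with data (\ref{data}) satisfies (S) for $t>0$ and (\ref{bounds}) for $t\ge C$.
Here $C$ and $\varpi$ depend only on $f$, $g_{\min}$, $g_{\max}$ and $A$.

(ii) A transition front exists. Every transition front satisfies (S) and (\ref{bounds}) for all
$t\in\Rm$, with $C$ and $\varpi$ depending only on $f$, $g_{\min}$ and $g_{\max}$.
\end{thm}

The condition $\theta<1/2$ is optimal for (i), and for Theorem \ref{thm:speed}. If $\theta\ge1/2$,
the step evolves by the heat equation, $T<1/2$ on $x>0$, and nothing burns.

Section \ref{sec:front} proves Theorem \ref{thm:front}. In contrast with \cite{NR}, the temperature
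need not increase in time and $\xi(t)$ may retreat, so the main task is to exclude a precursor that
leaves fuel unburnt. Section \ref{sec:control} shows that a small change of the medium ahead of
a front can make it follow any nearby front. The reason is that $g$ enters the law
$Y=\exp(-g\int f(T)dt)$ nonlinearly. When $g$ is rough, this lets a perturbation depending on $x$
alone act on the whole history of burning at $x$. Section \ref{sec:wave} turns this control into a
coupling and proves Theorems \ref{thm:speed} and \ref{thm:wave}.

The route from linear controllability to ergodicity is due to Hairer and Mattingly \cite{HM} and,
for bounded noise, to Kuksin, Nersesyan and Shirikyan \cite{KNS}. From \cite{KNS} we take the form
of (H1), the coupling by a finite-dimensional change of the noise, and the idea that roughness of the
noise yields observability. Their theorem assumes a smoothing solution map and global contraction for
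one value of the noise, and we have neither. For finiteness of the set of statistical regimes of
random maps in finite dimensions, see \cite{Ar}. Exponential weights for fronts go back to \cite{Sat}.

The letters $c,C$ denote positive constants that may change from line to line. They are uniform over
the media under consideration. Solutions are mild solutions, bounded on bounded time intervals, and
$\Gamma(t,x)=(4\pi t)^{-1/2}e^{-x^2/4t}$.

\section{Existence and width of transition fronts}\label{sec:front}

\subsection*{The ignition interface}

In this section $(T,Y)$ is either a transition front or the solution with data (\ref{data}). The
function $v=T-\theta$ satisfies
\begin{equation}\label{v}
v_t=v_{xx}+qv,\qquad 0\le q\le Q:=g_{\max}\,{\rm Lip}(f),\qquad q=0\ \hbox{ where }v\le0 .
\end{equation}
In particular $v$ is a supersolution of the heat equation. We use Angenent's theorem \cite{Ang}: for a
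bounded nonzero solution of $v_t=v_{xx}+qv$ with bounded $q$, the number of sign changes does not
increase, the zeros are isolated after the initial time, and a multiple zero is preceded by at least two
sign changes. Hence $v(t,\cdot)$ always has exactly one zero $\xi(t)$, and $\xi$ is continuous. For $h>0$
the function $T(t,x+h)-T(t,x)$ solves the heat equation in $\{x>\xi(t)\}$ and is nonpositive on the
parabolic boundary. Thus (S) holds at all times. The same theorem shows that (S) passes to limits of
solutions that satisfy (\ref{bounds}) uniformly.

Let $\tau(y)=\inf\{t:\xi(t)\ge y\}$. For the Cauchy problem we put $\tau(y)=0$ when $y\le0$. Let $\mu$
be the heat release measure $-Y_t\,dt\,dx$, to which we add $\delta_0(dt)\,T_0\,dx$ for the Cauchy
problem. Then
\begin{equation}\label{duh}
T(t,x)=\iint_{s<t}\Gamma(t-s,x-y)\,\mu(ds\,dy).
\end{equation}
For a transition front this holds because (\ref{bounds}) gives
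\begin{equation}\label{past}
\big(\Gamma(t-s,\cdot)*T(s,\cdot)\big)(x)\to0\qquad\hbox{as }s\to-\infty .
\end{equation}

\begin{lemma}\label{lem:cold}
Let $N\ge1$ and let $k$ be an integer, with $k\ge0$ for the Cauchy problem. Suppose that
$\tau(i+1)-\tau(i)\le N$ for all integers $i<k$. Then for $t\le\tau(k)$ and $x\ge k+1$,
\[
T(t,x)\le\theta e^{-(x-k-1)/N}\qquad\hbox{and}\qquad T(t,x)\le\theta-c/N .
\]
\end{lemma}
{\bf Proof.} The hypothesis gives $\xi(t)\le\ell(t):=k+1-(\tau(k)-t)/N$ for $t\le\tau(k)$. To the right of
$\ell$, both $T$ and $\theta e^{-(x-\ell(t))/N}$ solve the heat equation. The maximum principle, with
(\ref{data}) or (\ref{past}), gives the first bound. On the strip $k\le x\le k+1+N$ the function $\theta-T$
solves the heat equation, is nonnegative, and is at least $\theta/2$ on the right edge. It is therefore at
least $\theta(x-k)/(2N+2)$. Taking $x=k+1$ and using (S) gives the second bound. \qed

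\subsection*{The fuel behind the interface}

The next proposition is the main estimate of this section. Its hypothesis is very weak, and this is what
allows us to close a bootstrap. We prove it at the end of the section.

\begin{prop}\label{prop:burn}
For each $\eta>0$ there is $L_0=L_0(\eta,f,g_{\min},g_{\max})$ with the following property. Let $L\ge L_0$
be an integer and let $t=\tau(y+L)<\infty$. Suppose that the solution is defined on a neighborhood of
$[t-L^{5/4},t]$, and that $T\le\theta-e^{-\sqrt L}$ on $[t-L^{5/4},t]\times[y+L+1,\infty)$. Then
\[
\int_y^{y+1}Y(t+L,x)\,dx\le\eta .
\]
\end{prop}

\subsection*{The waiting time bound}

\begin{prop}\label{prop:wait}
There is $N_0$ such that $\tau(j+1)-\tau(j)\le N_0$ for all integers $j$. It depends only on $f$,
$g_{\min}$, $g_{\max}$ and, for the Cauchy problem, on $A$.
\end{prop}
{\bf Proof.} We claim that the following holds for all large $N$: if $\tau(i+1)-\tau(i)\le N$ for all $i<j$,
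then $\tau(j+1)-\tau(j)\le N/2$. For the Cauchy problem the proposition then follows by induction on
$j\ge0$. For a transition front, the supremum of the waiting times over sufficiently negative $j$ is finite
by (\ref{bounds}). The claim shows that it is at most $N_0$, and induction applies again.

Fix $\eta\in(0,1/4)$ with $(1-\eta)/(1+\eta)>2\theta$, and let $L=\lceil N^{1/4}\rceil$. Call an integer $y$
\emph{regular} if
\[
\mu\big([\tau(y),\tau(y+L)+L]\times[y,y+1]\big)\ge1-\eta .
\]
For large $N$ we have $c/N\ge e^{-\sqrt L}$. Lemma \ref{lem:cold} and Proposition \ref{prop:burn} then show
that, for a transition front, every $y\le j-L$ is regular. For the Cauchy problem there may be exceptions,
with $-A-1<y<0$ or with $y\ge0$ and $\tau(y+L)\le L^{5/4}$. Since $T\le e^{-x+(1+Q)t}$, there are at most
$CL^{5/4}$ of these.

We estimate $T(t,j+1)$ at $t=\tau(j)+N/2$. Put $\rho_i=(1+\eta)^iN/2$. For $i\ge0$, let $z_i\in[0,\infty]$
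be the least integer $z\ge0$ with $t-\tau(j-z)\ge\rho_i$. Then $z_0=0$ and $z_i\ge\rho_i/N-1$. Suppose that
$z_i+L\le z<z_{i+1}$ and that $j-z$ is regular. Then heat $1-\eta$ is released in $[j-z,j-z+1]$ at times $s$
with $\rho_{i-1}\le\rho_i-L\le t-s\le\rho_{i+1}$. For such $s$,
$\Gamma(t-s,\cdot)\ge(1+\eta)^{-1}\Gamma(\rho_{i-1},\cdot)$. Hence (\ref{duh}) gives
\[
T(t,j+1)\ge\frac{1-\eta}{1+\eta}\sum_{i\ge0}
\Big(\int_{z_i}^{z_{i+1}}\Gamma(\rho_{i-1},z)\,dz-\frac{CL^{5/4}}{\sqrt{\rho_{i-1}}}\Big).
\]
The error terms add up to $O(N^{5/16-1/2})$. With $E(u)=\int_u^\infty\Gamma(1,z)dz$, the $i$-th integral is
\[
E\Big(\frac{z_i}{\sqrt{\rho_{i-1}}}\Big)-E\Big(\frac{z_{i+1}}{\sqrt{\rho_{i-1}}}\Big)
\ \ge\ E\Big(\frac{z_i}{\sqrt{\rho_{i-1}}}\Big)-E\Big(\frac{z_{i+1}}{\sqrt{\rho_{i}}}\Big).
\]
The right sides telescope to $E(0)-E(\infty)=1/2$. Thus $T(t,j+1)>\theta$ for large $N$, which proves the
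claim. \qed

\subsection*{Completion of the proof of Theorem \ref{thm:front}}

Fix $N=N_0$ and the corresponding $L$ and $\eta$. We now know that $|\tau(y)-\tau(x)|\le C(1+|x-y|)$, and
that all but boundedly many integers are regular. Write $\rho=t-\tau(x)$. When $\rho$ is large, each regular
cell within distance $\rho^{2/3}$ of $x$ releases heat $1-\eta$ at times $s$ with $t-s=\rho(1+o(1))$.
By (\ref{duh}), $T(t,x)\ge1-2\eta>\theta$ for $\rho\ge C$. Consequently
\begin{equation}\label{Ydecay}
Y(t,x)\le Ce^{-c(t-\tau(x))}.
\end{equation}

So each point $y$ releases heat only after time $\tau(y)$, at an exponentially decaying rate. Its total
release is exactly $1$, except for $y\in[-A,0]$ in the Cauchy problem, where it is at most $2$. In
(\ref{duh}) we always have $t-s\le\rho+C(1+|x-y|)$. This bounds $T$ when $\rho$ is bounded above. As
$\rho\to\infty$, the part of (\ref{duh}) with $|x-y|\le\rho^{2/3}$ and $s-\tau(y)\le\rho^{2/3}$ tends to $1$.
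Later releases at these points are negligible by (\ref{Ydecay}). At the other points the kernel is at most
$Ce^{-c|x-y|^{1/2}}$. Hence $T\le C$, and $T\to1$ uniformly as $\rho\to\infty$.

Let $\xi^*(t)=\sup\{y:\tau(y)\le t\}$. Lemma \ref{lem:cold} now gives $T\le Ce^{-(x-\xi^*(t))/N}$ on all of
$\Rm$. Since $T_t\le T_{xx}+QT$, it follows that $\xi^*(t+s)\le\xi^*(t)+C(1+s)$. Therefore
$t-\tau(x)\ge c(\xi^*(t)-x)-C$. For the Cauchy problem this holds when $x\ge-A$. When $x<-A$ we have $Y=0$,
and $T$ is close to $1$ if either $t$ or $|x|$ is large. This proves the bounds on $T$ and $Y$ in (\ref{bounds})
with $\xi^*$ in place of $X$. The bounds on $Y$ in turn give $|X-\xi^*|\le C$.

Next, $X'=\int gf(T)Y\,dx\le C$. On a unit interval at a large fixed distance behind $\xi^*(t)$ we have
$T\ge1-2\eta$ and $Y\ge e^{-C(t-\tau(x))}\ge c$. For the Cauchy problem we need this interval to lie in $x>0$,
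which is true for $t\ge C$. Hence $X'\ge c$.

To construct a transition front, start from a step at $x=-n$ and shift time so that $X(0)=0$. The starting
times tend to $-\infty$. By parabolic regularity a subsequence of the temperatures converges locally uniformly,
and then so does $Y=\exp(-g\int f(T)dt)$. The limit satisfies (\ref{bounds}) and (S). \qed

\subsection*{The proof of Proposition \ref{prop:burn}}

If fuel remains where $v>0$, then $v$ grows exponentially. We must exclude the possibility that $v$ is too small
for this growth to matter before the interface retreats. The first step is a Harnack inequality that holds across
the interface.

\begin{lemma}\label{lem:harnack}
There are $R\ge3$ and $c>0$, depending only on $Q$, such that $\cA(t,y)=\int_{y-R}^{y+R}|v(t,x)|dx$ satisfies
$\cA(t+2,y')\ge c\,\cA(t,y)$ whenever $|y-y'|\le1$.
\end{lemma}
{\bf Proof.} Let $B=[y-R-2,y+R+2]$. Let $w$ solve the heat equation in $B$ with zero boundary values and
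$w(t)=|v(t)|$. Then $w(t+2)\ge c(R)\cA(t,y)$ on $[y-R,y+R]$. Until $\xi$ enters $B$ we have $|v|\ge w$. So we may
assume that there is a first time $t'\in[t,t+2)$ with $\xi':=\xi(t')\in B$.

Put $s=t+2-t'$ and $P_\pm=\Gamma(s,\cdot)*v_\pm(t')$, where $v_\pm=\max(\pm v,0)$. Then $P_++P_-\ge w(t+2)$, and
(\ref{v}) gives
\[
P_+-P_-\le v(t+2)\le e^{2Q}P_+-P_- .
\]
Hence $|v(t+2)|\ge(P_++P_-)/3$ wherever $P_-/P_+\notin[1/2,2e^{2Q}]$.

The derivative of $\log(P_-/P_+)$ at $z$ is $(m_--m_+)/2s$, where $m_\pm$ is the mean of the density proportional
to $v_\pm(t',x)\Gamma(s,z-x)$. Clearly $m_+\le\xi'$. By (S), $v_-$ is nondecreasing. So $m_-$ is at least the mean
of the Gaussian conditioned on $x>\xi'$, which is at least $\xi'+cs/(\sqrt s+(\xi'-z)_+)$. Thus
\[
\frac{d}{dz}\log\frac{P_-}{P_+}\ge\frac{c}{2+(\xi'-z)_+}
\]
with an absolute constant $c$. Between $y-R+2$ and $y+R-2$ the logarithm increases by at least $c\log((R+1)/3)$.
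We choose $R$ so that this exceeds $\log(4e^{2Q})$. Then $|v(t+2)|\ge c\,\cA(t,y)$ on all of $[y-R+1,y-R+2]$ or on
all of $[y+R-2,y+R-1]$. \qed

\medskip
We now prove the proposition. Translate space so that $y+L=0$. Then $\xi(t)=0$, and $\xi\le0$ at earlier times.
For $s\in[t-L^{5/4},t]$ and $x\ge R+1$ we have $\cA(s,x)\ge e^{-\sqrt L}$. Set
\[
h=\lceil L^{1/8}\rceil,\qquad n=\lceil L/h\rceil,\qquad t_i=t-2h^2(n-i),\quad 0\le i\le n .
\]

\emph{Step 1: the interface cannot retreat quickly.} Applying Lemma \ref{lem:harnack} $4L$ times gives
$\cA(s,x)\ge e^{-CL}$ on $[t_0,t]\times[-3L,0]$. Let $\ell=C'h\sqrt L$ with $C'$ large. If $s\in[t_0,t]$,
$\xi(s)\ge-2L$ and $0<\Delta\le2h^2$, then
\[
v(s+\Delta,\xi(s)-\ell)\ge\Gamma(\Delta,R)e^{-CL}-\theta e^{-\ell^2/4\Delta}>0 .
\]
So $\hat\xi=\max(\xi,-2L)$ drops by at most $\ell$ within each interval $[t_i,t_{i+1}]$. Its oscillation $o_i$
over that interval is at most $\hat\xi(t_{i+1})-\hat\xi(t_i)+2\ell$. Therefore
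$\sum_io_i\le2L+2n\ell\le CL^{3/2}$.

\emph{Step 2: a chain that seldom meets the interface.} For $y_0\in[R+1,R+1+L^{0.9}]$ put $y_i=y_0-ih$. Call $i$
bad if $\xi$ visits $[y_i-3h,y_i+3h]$ during $[t_i,t_{i+1}]$. The set of $y_0$ for which $i$ is bad has measure
at most $o_i+6h$. We can therefore choose $y_0$ with at most $CL^{0.6}$ bad indices.

If $i$ is not bad, comparison with the Dirichlet heat equation on $[y_i-3h,y_i+3h]$ gives
$\cA(t_{i+1},y_{i+1})\ge(c/h)\cA(t_i,y_i)$. If $i$ is bad, Lemma \ref{lem:harnack} gives the same inequality with
the factor $e^{-Ch^2}$. For large $L$ we obtain
\[
\cA(t,y_n)\ge\exp\big(-\sqrt L-CL^{7/8}\log L-CL^{0.85}\big)\ge e^{-L^{0.9}},\qquad |y_n+L|\le2L^{0.9}.
\]

\emph{Step 3: growth.} At time $t$ we have $v>0$ on $x<0$ and $v\ge-\theta$ everywhere. Comparison with the heat
equation gives
\[
v(s,x)\ge cL^{-1/2}e^{-CL^{0.8}}e^{-L^{0.9}}-e^{-L/16}\ge e^{-2L^{0.9}}
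\qquad\hbox{for }\tfrac L2\le s-t\le L,\ \ |x+L|\le L^{0.9}.
\]
In this region $v_s\ge v_{xx}+V(x)\min(v,1)$, where $V=\kappa g_{\min}Y(t+L,\cdot){\bf 1}_{[-L,-L+1]}$.

Suppose that the conclusion fails, so that $\int V\ge c\eta$. Take an interval centered at $-L$ of length $C/\eta$.
Testing with a tent function shows that $\partial_x^2+V$ has a principal Dirichlet eigenvalue
$\lambda\ge c(\eta)>0$ on it. The eigenfunction $\phi$, with $\max\phi=1$, is at least $c(\eta)$ on $[-L,-L+1]$ by
the Harnack inequality. The function
\[
\min\big(1,e^{-2L^{0.9}+\lambda(s-t-L/2)}\big)\phi(x)
\]
is a subsolution. Hence $v\ge c(\eta)$ on $[t+3L/4,t+L]\times[-L,-L+1]$. It follows that
$Y(t+L,\cdot)\le e^{-c(\eta)L}$ on $[-L,-L+1]$, which is a contradiction for large $L$. \qed

\section{Stabilization of a front by the medium}\label{sec:control}

\subsection*{The state of a front}

This section is deterministic. Let $\cK\subset C[0,1]$ be a compact set of profiles with values in
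$[g_{\min},g_{\max}]$, and consider media all of whose cells belong to $\cK$. Fix initial data (\ref{data}). Let
$C_*$ be a constant for which (\ref{bounds}) holds for these data and for all transition fronts.

Choose an integer $r$ such that (\ref{bounds}) forces $T\le\theta/2$ and $Y=1$ for $z\ge r-1$. Define $\sigma_n$ by
$X(\sigma_n)=n-r$, so that $C_*^{-1}\le\sigma_{n+1}-\sigma_n\le C_*$. The $n$-th \emph{state} of the solution is
\[
S_n=\big(T(\sigma_n,n+\cdot),\ Y(\sigma_n,n+\cdot),\ g(n+\cdot)|_{x<0}\big).
\]
For the Cauchy problem we only consider $n\ge n_0$, with $n_0$ large. Up to time $\sigma_n$ nothing reacts in
$x\ge n-1$. Hence $S_n$ is unaffected by the cells $\omega_k$ with $k\ge n$, and $S_{n+1}$ and
$\sigma_{n+1}-\sigma_n$ are functions of $(S_n,\omega_n)$. When we start a solution from a state, we set
$\sigma_0=0$.

Let $a=1/(4C_*)$ and $\|u\|=\int|u|e^{ax}dx$. The distance between states is
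\[
d(s,\tilde s)=\|\tilde T-T\|+\|\tilde Y-Y\|+\|(\tilde g-g){\bf 1}_{x<0}\| .
\]
The difference $(u,y)=(\tilde T-T,\tilde Y-Y)$ of two solutions, in media $g$ and $\tilde g=g+G$, satisfies
\begin{equation}\label{lin}
u_t=u_{xx}+F,\qquad y_t=-F,\qquad F=\alpha y+\beta u+\gamma G,
\end{equation}
with
\begin{equation}\label{secant}
\alpha=\tilde gf(\tilde T),\qquad\beta=gY\,\frac{f(\tilde T)-f(T)}{\tilde T-T},\qquad\gamma=f(\tilde T)Y .
\end{equation}
For any system (\ref{lin}) with $\alpha\ge0$,
\begin{equation}\label{lip}
\frac d{dt}\big(\|u\|+\|y\|\big)\le a^2\|u\|+2\|\beta u+\gamma G\| .
\end{equation}
Note that the size of $\alpha$ does not enter.

Let $\cS$ be the set of all states of transition fronts and of the solution with the given data, in all media with
cells in $\cK$. It is compact. Indeed, the temperatures are uniformly Lipschitz, the functions $\int^tf(T)ds$ are
locally uniformly Lipschitz, (\ref{bounds}) controls the tails, and limits with $n\to\infty$ are states of
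transition fronts. By Theorem \ref{thm:front}, the map $(S_0,\omega_0)\mapsto S_1$ takes $\cS\times\cK$ into $\cS$.
This map and $\sigma_1$ are continuous, by (\ref{lip}) and the bound $X'\ge1/C_*$.

\subsection*{The contraction estimate}

The next statement involves two constants $R$ and $C_1$, fixed in the proof of Lemma \ref{lem:lin}. They depend only
on $f$, $g_{\max}$ and the bounds (\ref{bounds}). Let $K\subset\cK$ be a compact set of rough profiles, and let
$\omega=(\omega_0,\dots,\omega_{N-1})\in\cK^N$ be a block of cells. Put $M=N-1$. Call $k$ \emph{good} if $k+R\le M$
and $\omega_k,\dots,\omega_{k+R-1}\in K$. Define
\[
w_0=0,\qquad w_{k+1}-w_k=\begin{cases}a/4,&k\hbox{ good},\\-C_1,&\hbox{otherwise},\end{cases}
\qquad W(\omega)=w_M .
\]
We call a triple $\tilde s$ \emph{admissible} if $\tilde T$ is bounded and nonnegative, $0\le\tilde Y\le1$ and
$0\le\tilde g\le g_{\max}+1$. We identify an array $h=(h_{kj})_{k<N,\,j\le m}$ with the perturbation of the medium
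that equals $\sum_jh_{kj}e_j$ on cell $k$.

\begin{prop}\label{prop:squeeze}
There are $m$ and $C_K$, and for each $N\ge2$ there are $\delta_N>0$ and $C_N$, with the following property. Let
$s\in\cS$, and let $\tilde s$ be admissible with $d=d(s,\tilde s)\le\delta_N$. Then there is a map
$\omega\mapsto h(\omega)$ on $\cK^N$, measurable in $(s,\tilde s)$, such that
\[
\sup|h|+{\rm Lip}(h)\le C_Nd\qquad\hbox{and}\qquad d(S_N,\tilde s')\le C_Ke^{-W(\omega)}d .
\]
Here $S_N$ and $\sigma_N$ belong to the solution started from $s$ in the medium $\omega$. The triple $\tilde s'$ is
obtained by starting from $\tilde s$ in the medium $\omega+h(\omega)$, extended by zero to $x>N$, running until the
same time $\sigma_N$, and moving the origin to $N$.
\end{prop}

The extension by zero is harmless when the perturbed solution satisfies (S). If its interface reached $N$ by time
$\sigma_N$, then at the first such moment $\tilde T-T\ge\theta/2$ on $[N-1,N]$. For small $\delta_N$ this
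contradicts (\ref{lip}).

\subsection*{The linearized problem}

Let $(T,Y)$ start from $s\in\cS$ in the medium $\omega$. Consider (\ref{lin}) with
\begin{equation}\label{coef}
\beta=gYf'(T)\ \hbox{ on }\Rm,\qquad\alpha=gf(T),\quad\gamma=f(T)Y\ \hbox{ on }x>0,
\end{equation}
where $f'=0$ on $(-\infty,\theta]$. On $x<0$ we allow $\alpha$ and $\gamma$ to be any measurable functions with
values in $[0,(g_{\max}+1)\sup f]$.

\begin{lemma}\label{lem:lin}
There are $m$ and $C$, depending on $K$ but not on $N$, $s$, $\omega$, $\alpha$ or $\gamma$, with the following
property. Let $u(0)$, $y(0)$ and $G|_{x<0}$ be given, with norms adding up to $d$. Then there is an array
$h=(h_{kj})_{k<M,\,j\le m}$ such that, with $G=h$ on $x>0$,
\[
\|u(\sigma_M)\|+\|y(\sigma_M)\|\le Ce^{aM-w_M}d,\qquad\sum_{k,j}e^{w_k}|h_{kj}|\le Cd .
\]
\end{lemma}
{\bf Proof.} \emph{Step 1: duality.} The adjoint system for $\Phi=(\varphi,\psi)$ on $[0,\sigma_M]$ is
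\[
-\varphi_t=\varphi_{xx}+\beta(\varphi-\psi),\qquad-\psi_t=\alpha(\varphi-\psi).
\]
We use the dual norm $\|\Phi\|_*={\rm ess\,sup}\,e^{-ax}\max(|\varphi|,|\psi|)$. Since $\alpha\ge0$, the value
$\psi(t,x)$ is an average of $\psi(t',x)$ and of the values of $\varphi(\cdot,x)$ on $[t,t']$. Hence for $t\le t'$,
\begin{equation}\label{back}
\|\Phi(t)\|_*\le\exp\Big(a^2(t'-t)+2\int_t^{t'}\sup_x|\beta|\,ds\Big)\|\Phi(t')\|_* .
\end{equation}
The factor is at most $e^{C_0}$ when $t'-t\le C_*$. We set $C_1=C_0+1$. Define
\[
O(x)=\int_0^{\sigma_M}\gamma(\varphi-\psi)\,dt,\qquad O_{kj}=\int_0^1O(k+x)e_j(x)\,dx .
\]
Differentiation in time gives
\begin{equation}\label{pair}
\int(u\varphi+y\psi)\,dx\,\Big|_{t=0}^{t=\sigma_M}=\int GO\,dx .
\end{equation}
We will show that, for some $m$ and $C$,
\begin{equation}\label{obs}
\max_{0\le n\le M}e^{an-w_n}\|\Phi(\sigma_n)\|_*\le
C\Big(e^{aM-w_M}\|\Phi(\sigma_M)\|_*+\max_{k<M,\,j\le m}e^{-w_k}|O_{kj}|\Big).
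\end{equation}

This implies the lemma. Consider the linear functional
\[
\ell(\Phi(\sigma_M))=\int(u\varphi+y\psi)(0,x)\,dx+\int_{x<0}GO\,dx .
\]
Since $w_n\le an/4$, it is bounded by $Cd$ times the left side of (\ref{obs}). By the Hahn--Banach theorem,
$\ell=\ell_1-\sum h_{kj}O_{kj}$, where $\ell_1$ has norm at most $Ce^{aM-w_M}d$ and $\sum e^{w_k}|h_{kj}|\le Cd$.
With this $h$, (\ref{pair}) says that $(u,y)(\sigma_M)$ represents $\ell_1$.

\emph{Step 2: a limiting adjoint solution.} Suppose that (\ref{obs}) fails along a sequence with $m,C\to\infty$.
Move the origin of space and time to $(n,\sigma_n)$, where $n$ attains the maximum on the left, and subtract $w_n$
from the weights. After normalization,
\[
\|\Phi(0)\|_*=1,\qquad\|\Phi(\sigma_n)\|_*\le e^{w_n-an}\quad(0\le n\le M),
\]
and the bracket on the right of (\ref{obs}) tends to zero. By (\ref{back}), the remaining length $M$ tends to
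infinity. Also the index $0$ is good, since otherwise $1\le e^{C_0-C_1-a}$. Because $a^2\sigma_n\le an/4$, we have
\begin{equation}\label{decay}
e^{a^2t}\|\Phi(t)\|_*\le Ce^{-ct},
\end{equation}
with constants independent of $K$ and $R$. Using (\ref{bounds}), fix $t_1$ such that $Ce^{-ct_1}\le1/4$ and
$T\ge1/2$ on $[t_1,\infty)\times(-\infty,1]$. Then fix the integer $R\ge2$ such that $T\le\theta/2$ on
$[0,t_1+1]\times[R-1,\infty)$.

Along a subsequence the states and the cells converge, and $T$, $\varphi$ and $\varphi_x$ converge locally
uniformly on $t\ge0$. The first $R$ limiting cells belong to $K$, so they are rough. On $x>0$ we have $Y=e^{-gI}$,
where $I(t,x)=\int_0^tf(T)ds$, and $(Y\psi)_t=-gf(T)Y\varphi$. Thus, in the limit,
\begin{equation}\label{psi}
(Y\psi)(t,x)=\int_t^\infty gf(T)Y\varphi\,ds .
\end{equation}
By Fubini's theorem the limit of $O(x)$ is $\Psi(x,g(x))$, where
\[
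\Psi(x,\lambda)=\int_0^\infty\varphi\,f(T)\,(1-\lambda I)e^{-\lambda I}\,dt,\qquad\lambda>0 .
\]
We have $O_{kj}\to0$ for $k<R$ and all $j$. As the $e_j$ have dense span, $\Psi(x,g(x))=0$ on each of the first $R$
cells.

\emph{Step 3: roughness.} The function $\Psi$ is analytic in $\lambda$. On $[0,R]$ we have
$|\varphi|+|\varphi_x|\le Ce^{-ct}$ and $I+|I_x|\le Ct$. So all $\lambda$-derivatives of $\Psi$ are Lipschitz in
$x$, locally uniformly in $\lambda$.

We claim that $\partial_\lambda^n\Psi(x,g(x))=0$ on each of the first $R$ cells, for every $n$. If not, take the
least $n$ for which this fails, and an interior point $x_0$ of a cell where it fails. Put
$H=\partial_\lambda^{n-1}\Psi$, so that $H(x,g(x))\equiv0$. For $x,x'$ near $x_0$, the continuity of $g$ gives
\[
c|g(x)-g(x')|\le|H(x,g(x))-H(x,g(x'))|=|H(x',g(x'))-H(x,g(x'))|\le C|x-x'| .
\]
This contradicts roughness. Hence $\Psi(x,\cdot)\equiv0$ for $0<x<R$.

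Now $\Psi=\partial_\lambda\big(\lambda\int_0^\infty\varphi f(T)e^{-\lambda I}dt\big)$, and the expression in
parentheses tends to zero as $\lambda\to0$. So the image of the measure $\varphi f(T)\,dt$ under $t\mapsto I(t,x)$
has zero Laplace transform. This map is injective on the open set where $f(T)>0$. Therefore
\begin{equation}\label{vanish}
\varphi(t,x)=0\qquad\hbox{whenever }0<x<R\hbox{ and }T(t,x)>\theta .
\end{equation}
By (\ref{psi}), $\psi=0$ for $0<x<R$.

\emph{Step 4: the contradiction.} By (S) the set $\{T=\theta\}$ is null. So along the sequence,
$\beta(\varphi-\psi)\to0$ almost everywhere on $0<x<R$. With our choice of $R$, the limit $\varphi$ solves the
backward heat equation on $(0,t_1+1)\times(0,\infty)$. Thus $\varphi(t_1,\cdot)$ is analytic on $(0,\infty)$. It
vanishes on $(0,1)$ by (\ref{vanish}), and hence on all of $(0,\infty)$.

We return to the sequence. By (\ref{vanish}), $\varphi(t,1/2)\to0$ locally uniformly in $t\ge t_1$. Also
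$\sup_{x\le1/2}|\beta(t,x)|\le Ce^{-ct}$. The proof of (\ref{back}), applied on the half-line $x\le1/2$, gives for
every $t_2>t_1$
\[
\limsup\|\Phi(t_1){\bf 1}_{x\le1/2}\|_*\le C\limsup e^{a^2t_2}\|\Phi(t_2)\|_*\le Ce^{-ct_2}.
\]
So the left side is zero. We conclude that $\|\Phi(t_1){\bf 1}_{x<R}\|_*\to0$, and that $\varphi(t_1)\to0$ locally
uniformly on $\Rm$. For $t\le t_1$ the coefficient $\beta$ vanishes on $x\ge R-1$. Duhamel's formula and Gronwall's
inequality therefore give $e^{-ax}\beta(\varphi-\psi)\to0$ uniformly on $[0,t_1]\times\Rm$. By (\ref{decay}),
\[
1=\|\Phi(0)\|_*\le e^{a^2t_1}\|\Phi(t_1)\|_*+o(1)\le\tfrac14+o(1).
\]
This contradiction proves (\ref{obs}). \qed

\subsection*{The proof of Proposition \ref{prop:squeeze}}

Fix $N$ and a small $\eps>0$. Cover $K$ by finitely many $\eps$-balls centered in $K$. Cover the rest of $\cK$ by
finitely many balls of radius at most $\eps$, centered in $\cK$, that miss $K$. Take a subordinate Lipschitz
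partition of unity, and form the product partition $\{\chi_i\}$ on $\cK^N$, with centers $\omega^i$. If
$\chi_i(\omega)\ne0$, then $|\omega-\omega^i|\le\eps$ and $W(\omega^i)\ge W(\omega)$.

Let $(T^i,Y^i)$ and $(\tilde T^i,\tilde Y^i)$ start from $s$ and $\tilde s$ in the medium $\omega^i$, extended by
zero. Use the coefficients (\ref{coef}) of $(T^i,Y^i)$, completed on $x<0$ by $\alpha=\tilde gf(\tilde T^i)$ and
$\gamma=f(\tilde T^i)Y^i$. Call them $\alpha^i,\beta^i,\gamma^i$. Lemma \ref{lem:lin}, with data $\tilde s-s$, gives
an array $h^i$, a function $G^i$ and a solution $(u^i,y^i)$. After doubling the constant in the lemma we may take
$h^i$ to be the first suitable element of a fixed countable dense set containing $0$. This makes it measurable in
$(s,\tilde s)$. We define
\[
h(\omega)=\sum_i\chi_i(\omega)h^i .
\]
The first assertion of the proposition is then clear.

Let $\chi_i(\omega)\neq0$. Since $w_M-w_k\le a(M-k)$, we have $\|G^i\|\le Ce^{aN-W(\omega)}d$. For small $\eps$ the
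time $\sigma_N(\omega)$ lies in $[\sigma_M(\omega^i),\sigma_M(\omega^i)+2C_*]$. So (\ref{lip}) gives
\begin{equation}\label{main}
\|u^i(\sigma_N(\omega))\|+\|y^i(\sigma_N(\omega))\|+\|G^i\|\le Ce^{aN-W(\omega)}d,
\end{equation}
with $C$ independent of $N$.

The true difference solves (\ref{lin}) with the coefficients (\ref{secant}) and with $G=\sum\chi_iG^i$. By linearity
and (\ref{lip}), at time $\sigma_N$ it differs from $\sum\chi_i(u^i,y^i)$ by at most
\begin{equation}\label{err}
C_N\sum_i\chi_i\int_0^{\sigma_N}\big\|(\alpha-\alpha^i)y^i+(\beta-\beta^i)u^i+(\gamma-\gamma^i)G^i\big\|\,dt .
\end{equation}
The integrand vanishes on $x>N$. Heat kernel smoothing gives
$e^{ax}(|u^i|+|\tilde T^i-T^i|)\le C_Nd\,t^{-1/2}$. Gronwall's inequality in the uniform norm gives
$|T-T^i|+|Y-Y^i|+|\tilde T-\tilde T^i|\le C_N(\eps+d)$. Hence on $x<N$,
\[
|\alpha-\alpha^i|+|\gamma-\gamma^i|\le C_N(\eps+d\,t^{-1/2}).
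\]
In these bounds $C_N$ does not depend on $\eps$.

Both $|\beta|$ and $|\beta^i|$ are at most $C_Ne^{x/C_*}{\bf 1}_{x<N}$. As $\eps,d\to0$, their difference tends to
zero locally in measure, uniformly in $s$ and $\omega$. Indeed, by compactness we may assume that $T^i$ converges.
Then $T$ and $\tilde T$ have the same limit, this limit equals $\theta$ only on a null set, and $f$ is $C^1$ away
from $\theta$. So $\iint|\beta-\beta^i|t^{-1/2}dx\,dt\to0$.

Thus (\ref{err}) is at most $d$ once $\eps$ and $\delta_N$ are small. Since $W\le aN$, this error is absorbed in
(\ref{main}). Moving the origin to $N$ multiplies all norms by $e^{-aN}$, and the proposition follows. \qed

\section{Random traveling waves and their speeds}\label{sec:wave}

Let $\nu$ be the law of $\omega_0$. By (H1) its support $\cK$ is compact, and consists of the sums of the series
with coefficients in the supports of the $p_j$. The states $S_n$ form a Feller Markov chain on the compact space
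$\cS$.

\subsection*{Coupling of nearby fronts}

\begin{prop}\label{prop:couple}
There is $\rho>0$ such that, for $s,\tilde s\in\cS$ with $d(s,\tilde s)\le\rho$, the media ahead of the two states
can be coupled so that the following holds with probability at least $1/2$:
\begin{equation}\label{success}
d(S_n,\tilde S_n)\to0,\qquad\omega_n-\tilde\omega_n\to0,\qquad\sup_n|\sigma_n-\tilde\sigma_n|\le C .
\end{equation}
The coupling is built block by block. The probability that it is abandoned at the $l$-th block is at most $Cq^l$,
with $q<1$.
\end{prop}
{\bf Proof.} By (H2) and inner regularity there is a compact set $K$ of rough profiles with
$\frac a4\nu(K)^R>C_1(1-\nu(K)^R)$. Then $\Em W\to\infty$ as $N\to\infty$. Fix $N$ with $\Em W>\log C_K$. Since $W$
is bounded, there is $b\in(0,1)$ such that
\[
q:=\Em\big[(C_Ke^{-W})^b\big]<1 .
\]

Let $h$ be given by Proposition \ref{prop:squeeze}. The law of $\omega+h(\omega)$ is within $Cd$ of $\nu^N$ in total
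variation. To see this, condition on the $\zeta_{k,j}$ with $j>m$. The remaining coefficients form a vector $\zeta$
with a compactly supported Lipschitz density $p$. Extend $h$ to a function of all $\zeta$, with supremum and
Lipschitz constant at most $Cd$. For small $d$ the map $\zeta\mapsto\zeta+h(\zeta)$ is bi-Lipschitz, and the image
density at $\zeta+h(\zeta)$ is $p(\zeta)/\det({\rm Id}+Dh)=p(\zeta+h(\zeta))+O(d)$. So we can construct two blocks
$\omega,\tilde\omega$, each with law $\nu^N$, such that $\tilde\omega=\omega+h(\omega)$ with probability at least
$1-Cd$.

We repeat this construction for the pair $(S_N,\tilde s')$, and so on. Let $d_l$ be the distance within the pair
after $l$ blocks. We abandon the construction if $d_l>\delta_N$ or if $\tilde\omega\ne\omega+h(\omega)$. The
expectation of $d_l^b$, restricted to the event that the first $l$ blocks succeed, is at most $q^l\rho^b$. So the
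probability of abandoning at the next block is at most $Cq^l\rho^b$. For small $\rho$ these probabilities add up to
at most $1/2$.

If the construction is never abandoned, then $d_l\le\delta_N$ for all $l$, and $d_l\to0$ almost surely. The first
fact and (\ref{bounds}) give $|X-\tilde X|\le C$. The second gives $\omega_n-\tilde\omega_n\to0$. Finally, recenter
both solutions at $(\sigma_n,n)$ and let $n\to\infty$ along a subsequence. The limits are transition fronts in the
same medium that agree at arbitrarily negative times, so they coincide. Since $X'\ge1/C_*$, it follows that
$d(S_n,\tilde S_n)\to0$. \qed

\subsection*{Finitely many waves}

We prove Theorem \ref{thm:speed}(i) and all but the last assertion of Theorem \ref{thm:wave}. The chain has a
stationary measure, because it is Feller and $\cS$ is compact. Call a trajectory \emph{generic} for a stationary
measure $\mu$ if the empirical measures of $(S_n,\omega_n,\omega_{n+1},\dots)$ converge to
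$\mu\otimes\nu^{\mathbb N}$. If $\mu$ is ergodic, the random ergodic theorem \cite{Kif} says that from $\mu$-almost
every state the trajectory is almost surely generic for $\mu$. Such states are dense in the support of $\mu$. If one
of two trajectories satisfying (\ref{success}) is generic for $\mu$, then so is the other.

By Proposition \ref{prop:couple}, the supports of distinct ergodic measures are therefore at distance at least
$\rho$. So there are only finitely many of them, say $\mu_1,\dots,\mu_J$. Let $\mathcal E$ be the event that the
trajectory is generic for some $\mu_i$, and let $H(s)=\Pm_s(\mathcal E)$. The same proposition gives $H\ge1/2$ on the
$\rho/2$-neighborhood of the union of the supports.

Almost surely, every limit point of the empirical measures of $S_n$ is stationary. This follows from the Feller
property and the law of large numbers for bounded martingale differences. Each limit point is thus a mixture of the
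$\mu_i$, and so $H(S_n)\ge1/2$ infinitely often. The event $\mathcal E$ is shift invariant, so
$H(S_n)\to{\bf 1}_{\mathcal E}$ almost surely by L\'evy's zero--one law. Hence $\Pm_s(\mathcal E)=1$ for every
$s\in\cS$.

On a trajectory generic for $\mu_i$ we have
\[
\frac{\sigma_n}n\to\iint\sigma_1(s,\omega_0)\,\mu_i(ds)\,\nu(d\omega_0)=:\frac1{c_i},
\]
and so $X(t)/t\to c_i$. The limits of $(T,Y)(t,c't)$ follow from (\ref{bounds}).

It remains to identify stationary measures with waves. The two-sided stationary chain with marginal $\mu$ defines a
solution on $\Rm\times\Rm$ that satisfies (\ref{bounds}) and (S). After the normalization $X(0)=0$, its law is a
random traveling wave.

Conversely, consider a wave. If Definition \ref{def:wave}(iii) holds for one integer, then it holds for all larger
ones, and so for some $r'\ge r$, where $r$ is the integer fixed in Section \ref{sec:control}. By shift invariance,
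the medium on $x<0$ and the solution up to the time when $X=-r'$ are jointly independent of the medium on $x>0$. They
determine the solution up to time $\sigma_0$. So the states of the wave form a stationary version of our chain, whose
marginal determines the wave. Under this correspondence ergodic measures match ergodic waves. In particular, the
$P_i$ and $c_i$ do not depend on the initial data used to define $\cS$.

Finally, the restriction of $\Theta_n(g,T,Y)$ to a compact set is a continuous function of
$(S_{n-l},\omega_{n-l},\omega_{n-l+1},\dots)$ when $l$ is large. So genericity for $\mu_i$ gives the convergence in
Theorem \ref{thm:wave}. \qed

\subsection*{A highly reactive layer erases the past}

\begin{lemma}\label{lem:reset}
In the setting of Theorem \ref{thm:speed}(ii), let $\Lambda$ be sufficiently large. Then there are $n_1$, $p>0$ and
a triple $s_*$ such that $\Pm_s\big(d(S_{n_1},s_*)<\rho/2\big)\ge p$ for all $s\in\cS$.
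\end{lemma}
{\bf Proof.} \emph{Step 1: a reference solution.} Choose a rough profile $\omega_*$ whose coefficient $\zeta_0$ is
the midpoint of $U$, and whose other coefficients satisfy $p_j(\zeta_j)>0$. The reference solution starts from the
step in the periodic medium with profile $\omega_*$. Apply Section \ref{sec:control} to it, with both $\cK$ and $K$
replaced by $\{\omega_*\}$, and fix $N$ so that $C_Ke^{-W}\le1/2$. In Steps 1 and 2, the norm and all constants refer
to this application. They do not depend on $p_0$.

Consider a solution $(\tilde T,\tilde Y)$ that satisfies (S), with an arbitrary bounded medium $\tilde g\ge0$ on
$x<0$. Suppose that at time $0$ it is within $\eps$ of the step in the norm $\|\cdot\|$. We claim that for small
$\eps$, independent of $\tilde g$, its cells on $x>0$ can be chosen in the support of $\nu$ so that it converges to
the reference solution.

Take the first $n_0$ cells equal to $\omega_*$. The reference solution has no fuel on $x<0$, so $\gamma G=0$ in
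(\ref{lip}). The difference at time $\sigma_{n_0}$ is therefore at most $C\eps$.

At the start of each later block, form an auxiliary triple. We do this by deleting the fuel that remains on the
original half-line $x<0$, and replacing $\tilde g$ there by the reference medium. This triple is admissible. Let
$d_l$ be its distance from the reference state at the start of block $l$, and choose the cells of that block by
Proposition \ref{prop:squeeze}. In the current frame the deleted fuel has norm at most $\eps e^{-alN}$. We compare the
true and auxiliary solutions by (\ref{lip}), where again $\gamma G=0$. This gives
\[
d_0\le C\eps,\qquad d_{l+1}\le\tfrac12d_l+C\eps e^{-alN}.
\]
For small $\eps$ the construction never stops, and $d_l\le C\eps e^{-cl}$. It changes only the coefficients with
$j\le m$, and by at most $C\eps$. So they stay in $U$ and in the open sets $\{p_j>0\}$. This proves the claim.

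\emph{Step 2: fast fronts are close to the step.} The support of $\nu$ contains a profile $\omega^\sharp$ with
$\zeta_0=\Lambda'>\Lambda$. For large $\Lambda$ its values lie in $[\Lambda'/2,2\Lambda']$. Take any transition front
in the periodic medium with profile $\omega^\sharp$. Rescale space by $\sqrt{\Lambda'}$ and time by $\Lambda'$, and
apply Theorem \ref{thm:front}(ii) with $1/2\le g\le2$. At time $\tau(0)$ we find
\[
T\le C\min(1,e^{-\sqrt{\Lambda'}x/C}),\qquad|T-1|\le\varpi(-\sqrt{\Lambda'}x),\qquad Y\le Ce^{\sqrt{\Lambda'}x/C},
\]
and $Y=1$ on $x>0$. Here $C$ and $\varpi$ depend only on $f$. We fix $\Lambda$ so large that this pair is within
$\eps$ of the step. Up to time $\tau(0)$ the front is unaffected by the medium on $x>0$, so Step 1 applies to it.

\emph{Step 3: compactness.} We return to the space $\cS$ and the metric of the random medium. Let
$\cS^\sharp\subset\cS$ be the set of states of the fronts in Step 2. From any such state, the cells chosen in Step 1
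make the distance between $S_n$ and the $n$-th state of the reference solution tend to zero. This follows as at the end
of the proof of Proposition \ref{prop:couple}. The convergence is uniform on $\cS^\sharp$, because the bound on $d_l$
is uniform. Fix $n$ for which the distance is less than $\rho/2$, and let $s_*$ be the $n$-th reference state.

By continuity, every state in some neighborhood of $\cS^\sharp$ can be brought within $\rho/2$ of $s_*$ by $n$ cells.
By compactness, a sufficiently long run of cells $\omega^\sharp$ brings all of $\cS$ into this neighborhood. Let $n_1$
be the total number of cells. Then $\Pm_s(d(S_{n_1},s_*)<\rho/2)$ is positive and lower semicontinuous in $s$, and so
is bounded below on $\cS$. \qed

\subsection*{The proof of Theorem \ref{thm:speed}(ii)}

Start two chains from arbitrary states. Run them independently, $n_1$ cells at a time, until they are within distance
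$\rho$. By Lemma \ref{lem:reset} each attempt succeeds with probability at least $p^2$. Then start the coupling of
Proposition \ref{prop:couple}, and begin again if it is abandoned.

Almost surely one of these couplings is never abandoned. The number of cells used before it starts has bounded
expectation, by the bound $Cq^l$. The two trajectories are then generic for the same measure. Hence $J=1$, which also
completes the proof of Theorem \ref{thm:wave}. Moreover,
\begin{equation}\label{final}
\Em\sup_n|\sigma_n-\tilde\sigma_n|\le C .
\end{equation}

Let $\mu$ be the stationary measure and $c^*$ its speed. Starting the second chain from $\mu$ gives
$|\Em_s\sigma_n-n/c^*|\le C$ for all $s$ and $n$. Also $\Em_\mu X(t)-c^*t$ is bounded. Indeed, under $\mu$ the times
$\sigma_n$ are the Palm version of a stationary point process of intensity $c^*$. The stationary version is obtained
by reweighting $(S_0,\omega_0)$ and shifting time by at most $C_*$. By (\ref{final}), applied from the states $S_1$,
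the expected numbers of points in $[0,t]$ for the two versions differ by at most $C$. One more application of
(\ref{final}) gives $\sup_t|\Em X(t)-c^*t|<\infty$ for the Cauchy problem.

For the central limit theorem we use Gordin's martingale approximation (see \cite{HH}). Let $P$ be the transition
operator and let $\phi(s)=\Em_s\sigma_1-1/c^*$. We have shown that the sums $\sum_{k<n}P^k\phi$ are uniformly bounded.
A weak limit $\chi$ in $L^2(\mu)$ of their Ces\`aro means is bounded and solves $\chi-P\chi=\phi$. For the stationary
chain, $\sigma_n-n/c^*+\chi(S_n)$ is then a martingale with bounded, stationary and ergodic increments. By the
martingale central limit theorem, $(\sigma_n-n/c^*)/\sqrt n$ converges in law to ${\mathcal N}(0,D_0)$ for some
$D_0\ge0$. By (\ref{final}) the same is true from every initial state. Since $X(t)\ge n-r$ exactly when
$\sigma_n\le t$, the central limit theorem for $X(t)$ follows, with $D=(c^*)^3D_0$. \qed

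\end{document}
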